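\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\bb}{\mathfrak b}
\newcommand{\B}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Bun}{Bun}
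\DeclareMathOperator{\Frac}{Frac}

\title[The tilting conjectures for quasimaps]{The tilting conjectures for quasimaps\\ via fusion of two points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple, simply connected complex group. Feigin, Finkelberg, Kuznetsov and Mirkovi\'c constructed an action of the Langlands dual Lie algebra on the total intersection cohomology of Drinfeld's spaces of quasimaps from $\mathbb P^1$ to the flag variety of $G$. In 1997 they conjectured that the resulting module is the local cohomology of the dual nilpotent cone along a maximal nilpotent subalgebra, and in particular that it is tilting. They made a similar conjecture for coefficients in a convolution with a spherical perverse sheaf.

We prove both conjectures for all $G$, together with a $G$-equivariant refinement. Rotation of the curve splits the action into two commuting actions, located at $0$ and at $\infty$. When the rotation parameter tends to zero, they fuse into an action of a Takiff algebra. This makes the equivariant intersection cohomology a module of delta functions along a Borel subalgebra.
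\end{abstract}

\maketitle

\part*{Introduction}

The main result of this paper (Theorem~\ref{main}) identifies the global intersection cohomology of spaces of quasimaps as a representation of the Langlands dual Lie algebra. Let $G$ be a simple, simply connected group over $\C$, with flag variety $\B$ of dimension $\nu$. Let $Q^\alpha$ be Drinfeld's compactification of the space of maps $\mathbb P^1\to\B$ of degree $\alpha$. Write $\g=\n_-\oplus\h\oplus\n_+$ for the Lie algebra \emph{dual} to that of $G$, and $\cN\subset\g$ for its nilpotent cone. We construct an isomorphism of graded $\g$-modules
\begin{equation}\tag{$*$}\label{conj}
 \bigoplus_\alpha IH^*(Q^\alpha)\;\cong\;H^\nu_{\n_-}(\cN,\cO).
\end{equation}
More generally, we may convolve the $\IC$ sheaves with the spherical perverse sheaf attached to an irreducible $\g$-module $L_\eta$. The right-hand side is then tensored with $L_\eta$. All these modules are tilting.

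The isomorphism \eqref{conj} was conjectured for $\mathrm{SL}_n$ by Finkelberg--Kuznetsov \cite[\S6]{FK}, who defined the action using Laumon's small resolution. Feigin--Finkelberg--Kuznetsov--Mirkovi\'c constructed the action for every $G$, and stated \eqref{conj} and its version for $L_\eta$ in \cite[\S7]{FFKM}. These papers show that the two sides have the same character, and reduce the conjectures to the tilting property of the left-hand side. The introduction of \cite{FFKM} says that Gaitsgory had suggested proofs of conjectures in that paper, to appear later. We know of no published proof of either statement, even for $\mathrm{SL}_n$.

The closest positive results concern other spaces, and keep the equivariant parameter $\hbar$ of the rotation of $\mathbb P^1$ invertible. Braverman \cite{Br} identified the localized equivariant intersection cohomology of \emph{based} quasimaps with a Verma module. Shen \cite{Sh} obtained tilting modules for $\mathfrak{gl}_n$ from \emph{relative} quasimaps, in which the source curve may bubble. By contrast, \eqref{conj} is a statement at the point where all equivariant parameters vanish. Being tilting is an open condition, so it does not pass to that point by specialization.

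Our proof has two ingredients. The first is a dimension estimate (Lemma~\ref{estimate}), which shows that certain correspondences are determined by their restrictions to the smooth locus. It yields the Chevalley relations equivariantly. It also shows that adding a defect at $0$ commutes with adding one at $\infty$. Estimates of this kind go back to \cite{FK,FFKM}.

The second is fusion. Once $\hbar$ is inverted, $\g$ acts diagonally through two commuting actions located at the poles, and the action at $\infty$ is a sum of Verma modules as in \cite{Br}. After multiplication by $\hbar$ the operators at $\infty$ are integral, and modulo $\hbar$ they commute with each other. This is the familiar degeneration of $\g\oplus\g$ to the Takiff algebra $\g\otimes\C[\epsilon]/\epsilon^2$, which also underlies the fusion product of \cite{FL}. It turns the $G$-equivariant cohomology into a module over $\Sym\g$. We identify this module by Poincar\'e duality and commutative algebra. It has so few endomorphisms of degree zero that the action of $\g$ is then forced.

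\part{Prelude on quasimaps}

All cohomology has complex coefficients.

\section{Quasimaps and their singularities}

Fix $T\subset B\subset G$, with Weyl group $W$, and let $r$ be the rank. Put $\Lambda=X_*(T)$. Let $I\subset\Lambda$ be the set of simple coroots, $\Lambda_+=\mathbb N[I]$, and $\Phi_+$ the set of positive coroots, with sum $2\rho$. For $i\in I$, let $\omega_i$ be the corresponding fundamental weight of $G$ and $h_i$ the corresponding simple root. We take $\h=X^*(T)\otimes\C$. Thus $\Phi_+$ is the set of positive roots of $\g$, and the $h_i$ are its simple coroots. Set $|\alpha|=\sum_i\langle\alpha,\omega_i\rangle$.

Let $C=\mathbb P^1$, and let $\Gr$ be the affine Grassmannian of $G$-bundles on $C$ trivialized away from $0$. For dominant $\mu\in\Lambda$, the orbit $\Gr^\mu$ has dimension $2|\mu|$. We fix a dominant $\eta\in\Lambda$ throughout, and let $L_\eta$ be the irreducible $\g$-module of highest weight $\eta$.

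\begin{defn}
For $\alpha\in\Lambda$, the variety $Q^\alpha=Q^\alpha_\eta$ parametrizes bundles $\mathcal E\in\overline{\Gr}{}^\eta$ together with invertible subsheaves $\cL_i\subset(V_{\omega_i})_{\mathcal E}$, of degrees $-\langle\alpha,\omega_i\rangle$, which satisfy the Pl\"ucker relations. We put $K=K^\alpha=\IC(Q^\alpha)[-\nu]$.
\end{defn}

For $\eta=0$ this is Drinfeld's space of quasimaps. In general it is the convolution diagram of \cite{FM}. The group $\GG=G\times\mathbb G_m$ acts on it, the second factor by rotating $C$ about $0$ and $\infty$.

For $\lambda\in X^*(T)$ put $\cL_\lambda=\bigotimes_i\cL_i^{\langle i,\lambda\rangle}$. Given a $\Lambda_+$-valued divisor $D$, let $q+D$ be the point obtained from $q$ by replacing $\cL_\lambda$ with $\cL_\lambda(-\langle D,\lambda\rangle)$. Every point is uniquely of the form $\varphi+D$, where all the subsheaves of $\varphi$ are subbundles. We call $D$ its \emph{defect}. The \emph{zastava space} $Z^\beta\subset Q^\beta_0$ consists of the quasimaps with no defect at $\infty$ and a fixed value there. Rotation contracts it to its \emph{vertex}, the constant map with defect $\beta\cdot0$.

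We use the following known facts.

\begin{prop}\label{known}\leavevmode
\begin{enumerate}
\item If $\alpha\in w_0\eta+\Lambda_+$, then $Q^\alpha$ is projective and irreducible of dimension $2|\alpha|+2|\eta|+\nu$. Otherwise it is empty. The locus of points of $Q^\gamma$ without defect lying over $\Gr^\mu$ is empty or smooth of dimension $2|\gamma|+2|\mu|+\nu$.
\item If $\varphi$ lies in that locus and the $p_a\in C$ are distinct, the stalk of $K$ at $\varphi+\sum\beta_ap_a$ is
\[
 \IC(\overline{\Gr}{}^\eta)_\mu[2|\gamma|]\otimes\bigotimes_a\Sym(\n_+[2])_{\beta_a}.
\]
\item \textup{(Factorization.)} Suppose $q\in Q^\alpha$ has no defect at $p$. In the classical topology, a neighborhood of $q+\beta p$ in $Q^{\alpha+\beta}$ is the product of a neighborhood of $q$ and a neighborhood of the vertex in $Z^\beta$. The second factor records the defect near $p$.
\item \textup{(Hecke property.)} Put $\eta^*=-w_0\eta$. Replacing $\cL_\lambda$ by $\cL_\lambda(-\langle\eta^*,\lambda\rangle\cdot0)$ and forgetting $\mathcal E$ defines a proper map $\kappa\colon Q^\alpha_\eta\to Q_0^{\alpha+\eta^*}$, and
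\[
 \kappa_*\IC(Q^\alpha_\eta)\cong\bigoplus_\mu L_\eta(\mu)\otimes\IC(Q_0^{\alpha-\mu}).
\]
Here $Q_0^{\alpha-\mu}$ is embedded by adding the defect $(\eta^*+\mu)\cdot0$.
\end{enumerate}
\end{prop}

For $\eta=0$, parts (1)--(3) are in \cite{FM} and \cite[\S3]{FFKM}. They are proved for the stack $\overline{\Bun}_B$ in \cite[Theorem 1.12 and \S\S2--3]{BFGM}. The case of general $\eta$ follows: the trivial bundle is open in $\Bun_G$, so $Q^\alpha_\eta$ is a $G$-torsor over an open substack of a locally trivial fibration in Schubert varieties over $\overline{\Bun}_B$. Part (4) is \cite[Theorem 13.2]{FM}, or \cite[Theorem 3.1.4]{BG}.

For $i\in I$, the space $Z^i$ is the plane of quasimaps $z\mapsto[z-u:c]$. There is a defect exactly when $c=0$, and it is then located at $u$. By factorization, $Q^\alpha$ is therefore smooth at any point over $\Gr^\eta$ whose defect consists of simple coroots at distinct points. The corresponding branches $c=0$ of the boundary are smooth and cross transversally.

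\begin{lem}\label{normal}
On the locus of points without defect at $p$, the embedding $q\mapsto q+ip$ is locally the zero section of a product with $\C^2$. Its normal bundle is an extension of $T_pC\otimes\cL_{h_i}^{-1}|_p$ by $T_pC$. The subbundle $T_pC$ is the direction in which $p$ moves.
\end{lem}

\begin{proof}
The first statement is factorization. Write $\B\to G/P_i$ as the projectivization of the rank two bundle $\cV_i\subset V_{\omega_i}\otimes\cO$ with weights $\omega_i$ and $\omega_i-h_i$. A point $q'$ close to $q+ip$ determines a reduction to $P_i$ near $p$, and hence a map $\cL_i'\to\cV_i$ there. In the coordinates of $Z^i$ this map is $(z-u,c)$. Its value at $p$ therefore cuts out our locus transversally.

The normal bundle is thus the fiber at $p$ of $\mathcal Hom(\cL_i(-p),\cV_i)$, which is $T_pC\otimes(\cL_i^{-1}\otimes\cV_i)|_p$. Now use $\cV_i/\cL_i=\cL_{\omega_i-h_i}$.
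\end{proof}

\section{Global cohomology}

We give the cohomology of $Q^\alpha$ the \emph{weight} $\alpha+2\rho$. In graded characters, $t^ne^\lambda$ records degree $2n$ and weight $\lambda$. Put
\[
 \Pi_\pm=\prod_{\beta\in\Phi_+}(1-t^{\pm1}e^\beta)^{-1},\qquad
 \pi=\sum_{w\in W}t^{\ell(w)},\qquad \chi=e^{2\rho}\ch L_\eta .
\]
Let $U^\alpha\subset Q^\alpha$ be the open set of points with no defect at $\infty$. For $\eta=0$, the second formula below is from \cite{FK,FFKM}.

\begin{prop}\label{characters}
The spaces $H^*(U^\alpha,K)$ and $H^*(Q^\alpha,K)$ vanish in odd degrees, and restriction from $Q^\alpha$ to $U^\alpha$ is surjective. Moreover,
\[
 \ch\bigoplus_\alpha H^*(U^\alpha,K)=\chi\,\pi\,\Pi_-,\qquad
 \ch\bigoplus_\alpha H^*(Q^\alpha,K)=\chi\,\pi\,\Pi_-\Pi_+ .
\]
\end{prop}

\begin{proof}
The map $\kappa$ does not change the defect at $\infty$. By the Hecke property we may therefore assume $\eta=0$.

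Evaluation at $\infty$ makes $U^\alpha$ a fibration over $\B$ with fiber $Z^\alpha$. By contraction, $H^*(Z^\alpha,K)$ is the stalk $\Sym(\n_+[2])_\alpha$ at the vertex, and $U^\alpha$ is simply connected. This gives the first formula. Since the Verdier dual of $K$ is $K[2\nu]$, the compactly supported cohomology of the $U^\alpha$ has character $\chi\pi\Pi_+$.

The locus in $Q^\alpha$ with defect exactly $\beta$ at $\infty$ is a copy of $U^{\alpha-\beta}$. By factorization and simple connectedness, the restriction of $K^\alpha$ to it has a filtration with associated graded $K^{\alpha-\beta}\otimes\Sym(\n_+[2])_\beta$. So every one of these loci has even compactly supported cohomology. The second formula follows, and so does the injectivity of $H_c^*(U^\alpha,K)\to H^*(Q^\alpha,K)$. The dual of this map is restriction.
\end{proof}

Let $\hbar$ be the equivariant Chern class of $T_\infty C$. For $\lambda\in X^*(T)$, let $x(\lambda)$ be the equivariant first Chern class of $\cL_\lambda^{-1}|_\infty$, and extend $x$ linearly to $\h$. The same classes on $\B$ give identifications
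\[
 R_0:=\Sym\h=H_G^*(\B),\qquad S:=R_0^W=H_G^*(\mathrm{pt}).
\]
We define
\[
 M_\hbar=\bigoplus_\alpha H^*_\GG(Q^\alpha,K),\quad
 M=\bigoplus_\alpha H^*_G(Q^\alpha,K),\quad
 A=\bigoplus_\alpha H^*(Q^\alpha,K),
\]
and $P_\hbar=\bigoplus_\alpha H^*_\GG(U^\alpha,K)$.

By parity, $M_\hbar$ is free over $S[\hbar]$, with $M=M_\hbar/\hbar M_\hbar$ and $A=M/S_{>0}M$. Poincar\'e duality gives a perfect symmetric $S[\hbar]$-valued pairing of degree $-2\nu$ on each weight space of $M_\hbar$. Restriction $M_\hbar\to P_\hbar$ is surjective, by Nakayama's lemma.

Finally, $P_\hbar$ is the $(B\times\mathbb G_m)$-equivariant cohomology of the fibers of the evaluation maps $U^\alpha\to\B$. These fibers have even cohomology, by the proof above and the Hecke property. Hence $P_\hbar$ is free over $R_0[\hbar]$, which acts through $x$.

\part{Correspondences}

\section{A dimension estimate}

For a closed $\GG$-stable subset $Y\subset Q^\alpha\times Q^{\alpha'}$, set
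\[
 \cC^d(Y)=H^{2\nu+d}_{\GG,Y}(Q^\alpha\times Q^{\alpha'},K\boxtimes K).
\]
Equivalently, this is the space of equivariant morphisms $\mathrm{pr}_1^*K\to\mathrm{pr}_2^!K[d]$ on $Y$. Such a cohomological correspondence gives an operator of degree $d$ on cohomology. The operator moves supports according to $Y$.

The transposed class $c^t$ gives the adjoint operator. The convolution of classes supported on $Y$ and on $Y'$ is supported on the composite of $Y$ and $Y'$, and gives the composite operator. Convolution commutes with restriction to open subsets. Where all the points involved are smooth points, it is the usual convolution in Borel--Moore homology \cite[\S2.7]{CG}.

Each $Y$ that we need is a finite disjoint union of locally closed \emph{strata} $\Sigma$ of the following kind. The points of $\Sigma$ are the pairs $(\varphi+D,\varphi+D')$, where $\varphi$ runs over the points of some $Q^\gamma$ without defect lying over some $\Gr^\mu$. The divisors $D$ and $D'$ have prescribed coefficients at $m$ distinct moving points, and possibly also at $0$ and $\infty$.

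Let $k$ and $k'$ be the numbers of points in the supports of $D$ and $D'$. Let $\varepsilon=0$ if $\mu=\eta$, and $\varepsilon=1$ otherwise. We put
\[
 d(\Sigma)=2(k+k'+\varepsilon-m).
\]

\begin{lem}\label{estimate}
Suppose that the strata with $d(\Sigma)=d$ form an open subset $Y^\circ\subset Y$, and that all other strata have $d(\Sigma)>d$. Then $\cC^d(Y)$ coincides with its non-equivariant analogue, and restriction to $Y^\circ$ is an isomorphism on it.
\end{lem}

\begin{proof}
By duality, the non-equivariant analogue of $\cC^j(Y)$ is $H^{2\nu-j}(Y,K\boxtimes K)^*$. A stratum has dimension $2|\gamma|+2|\mu|+\nu+m$. By Proposition~\ref{known}(2), the stalks of $K\boxtimes K$ on it lie in degrees at most
\[
 -4|\gamma|-4|\mu|-2k-2k'-2\varepsilon .
\]
Hence $H^j_c(\Sigma,K\boxtimes K)=0$ for $j>2\nu-d(\Sigma)$.

The numbers $d(\Sigma)$ are even. So $Y\setminus Y^\circ$ has no cohomology in degrees $\geq2\nu-d-1$, and restriction is an isomorphism non-equivariantly. The non-equivariant groups also vanish for $j<d$. As $\GG$ is connected, the equivariant and non-equivariant groups then agree in degree $d$.
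\end{proof}

\section{The Chevalley operators}

Let $Y_i\subset Q^\alpha\times Q^{\alpha+i}$ be the set of pairs $(q,q+ip)$. It is homeomorphic to $Q^\alpha\times C$. On its strata $k'=m$, so $d(\Sigma)=2(k+\varepsilon)$. Lemma~\ref{estimate} applies with $d=0$. The set $Y_i^\circ$ is irreducible and consists of pairs of smooth points, so $\cC^0(Y_i)$ is one-dimensional.

\begin{defn}
Let $e_i\in\cC^0(Y_i)$ be the class which restricts to the fundamental class of $Y_i^\circ$, and let $f_i=-e_i^t$. We let $\h$ act on the cohomology of $Q^\alpha$ through the weight $\alpha+2\rho$.
\end{defn}

Since $Y_i$ is irreducible, $e_i$ restricts to the fundamental class on the whole locus of pairs of smooth points.

\begin{prop}\label{chevalley}
On $M_\hbar$ we have $[e_i,f_j]=\delta_{ij}h_i$.
\end{prop}

\begin{proof}
Let $Y$ be the set of pairs $(q,q')\in Q^\alpha\times Q^{\alpha+i-j}$ such that $q+ip=q'+jp'$ for some $p,p'\in C$. It supports $e_j^te_i$ and $e_ie_j^t$, and it contains the diagonal if $i=j$.

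On its strata, $k+k'-m$ is the number of points common to the two defects. So Lemma~\ref{estimate} applies with $d=0$. The set $Y^\circ$ consists of the following pairs, where $\varphi$ has no defect and lies over $\Gr^\eta$:
\begin{enumerate}
\item[(a)] $(\varphi+jp',\varphi+ip)$ with $p\ne p'$;
\item[(b)] $(\varphi,\varphi)$, if $i=j$.
\end{enumerate}

Over (a), the product $e_ie_j^t$ has the single intermediate point $\varphi$. The projections of $Y_i$ and $Y_j$ to $Q^{\alpha-j}$ are submersions there. The product $e_j^te_i$ has the single intermediate point $\varphi+ip+jp'$, where $Y_i$ and $Y_j$ map to transversal branches of the boundary. Both products therefore restrict to the fundamental class of (a).

Over (b), the product $e_ie_i^t$ has no intermediate points, and vanishes. The intermediate points for $e_i^te_i$ are the $\varphi+ip$ with $p\in C$. They sweep out a smooth divisor. By Lemma~\ref{normal}, its normal bundle has degree $\langle\alpha,h_i\rangle+2$ along $C$. By the self-intersection formula, $e_i^te_i$ restricts to this multiple of the diagonal.

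Thus $e_j^te_i-e_ie_j^t=\delta_{ij}\langle\alpha+2\rho,h_i\rangle$ on $Y^\circ$, and hence on $Y$.
\end{proof}

The Serre relations will follow from the main theorem.

Let $y_i$ and $y_i'$ be the products of $e_i$ with the equivariant classes $[\infty]$ and $[0]$, pulled back from $C$ to $Y_i$. They have degree $2$. They are supported on the graphs of $q\mapsto q+i\cdot\infty$ and $q\mapsto q+i\cdot0$, respectively. Since $[\infty]-[0]=\hbar$ in $H^2_{\mathbb G_m}(C)$, we have
\begin{equation}\label{split}
 y_i-y_i'=\hbar e_i .
\end{equation}

\begin{lem}\label{points}\leavevmode
\begin{enumerate}
\item $y_iy_j'=y_j'y_i$ for all $i,j$.
\item $x(\lambda)\,y_i=y_i\,(x(\lambda)+\langle i,\lambda\rangle\hbar)$.
\item The morphism $y_i^ty_i\colon K^\alpha\to K^\alpha[4]$ restricts on $U^\alpha$ to multiplication by $\hbar(\hbar+x(h_i))$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), both sides are supported on the graph of $q\mapsto q+i\cdot\infty+j\cdot0$. On its strata $k'=m+2$, so Lemma~\ref{estimate} applies with $d=4$. On the open stratum, each side is a composite of Gysin maps for embeddings of smooth varieties. Both are therefore the fundamental class.

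Part (2) holds because adding $i\cdot\infty$ tensors $\cL_\lambda^{-1}|_\infty$ with $(T_\infty C)^{\langle i,\lambda\rangle}$.

For (3), let $\iota(q)=q+i\cdot\infty$. By Lemma~\ref{normal}, we have $\iota^!K^{\alpha+i}[2]\cong K^\alpha$ on $U^\alpha$. The endomorphisms of this sheaf are scalars. So $y_i$ is the Gysin morphism on $U^\alpha$, because it is so generically. Therefore $y_i^ty_i$ is the Euler class of the normal bundle, whose Chern roots are $\hbar$ and $\hbar+x(h_i)$.
\end{proof}

\part{Fusion and the main theorem}

\section{The action at infinity}

Let $\KK=\Frac S[\hbar]$ and $V=M_\hbar\otimes_{S[\hbar]}\KK$, so that $M_\hbar\subset V$. By the localization theorem, $V$ is the localized cohomology with supports in the fixed locus of $\mathbb G_m$.

A fixed point is a constant map over $C\setminus\{0,\infty\}$. Its defect $\beta$ at $\infty$ is locally constant on the fixed locus, since it is determined by the weights of $\mathbb G_m$ on the lines $\cL_\lambda|_\infty$. This gives a decomposition
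\[
 V=\bigoplus_{\beta\in\Lambda_+}V_\beta .
\]
Restriction to the $U^\alpha$ kills $V_\beta$ for $\beta\ne0$, and it identifies $V_0$ with $P_\hbar\otimes\KK$.

On $V_\beta$, the operator $c(\lambda)=x(\lambda)-\langle\beta,\lambda\rangle\hbar$ is multiplication by the class $\lambda\in H^2_G(\B)$, pulled back by the value of the constant map. These operators make $V$ a vector space over the field
\[
 \FF=\Frac R_0[\hbar]=R_0[\hbar]\otimes_{S[\hbar]}\KK .
\]

Put
\[
 E_i=y_i/\hbar,\qquad F_i=-E_i^t,\qquad E_i'=-y_i'/\hbar,\qquad F_i'=-(E_i')^t .
\]
By \eqref{split}, $e_i=E_i+E_i'$ and $f_i=F_i+F_i'$. In view of their supports, $E_i$ and $F_i$ change $\beta$ by $i$ and $-i$, while $E_i'$ and $F_i'$ preserve it. Lemma~\ref{points}(2) and its transpose show that $E_i$ and $F_i$ are $\FF$-linear.

\begin{prop}\label{verma}
The operators $E_i$ and $F_i$ are the Chevalley generators of an action $\xi\mapsto\xi^\infty$ of $\g$ on $V$, which commutes with all the $E_j'$ and $F_j'$. For this action
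\[
 V\cong V_0\otimes_\FF\Delta,
\]
where $\Delta$ is the Verma module over $\FF$ with lowest weight $\rho+c/\hbar$. For $h\in\h$ we have $h^\infty=\langle\rho,h\rangle+x(h)/\hbar$.
\end{prop}

\begin{proof}
By Lemma~\ref{points}(1) and its transpose, $[E_i,E_j']=[F_i,F_j']=0$. Now expand $[e_i,f_j]$. The four terms
\[
 [E_i,F_j'],\qquad[E_i',F_j],\qquad[E_i,F_j],\qquad[E_i',F_j']
\]
change $\beta$ by $i$, $-j$, $i-j$ and $0$, respectively. Proposition~\ref{chevalley} shows that the first two always vanish, and that all four vanish if $i\ne j$. For $i=j$ it gives $H_i+H_i'=h_i$, where $H_i=[E_i,F_i]$ and $H_i'=[E_i',F_i']$.

Thus primed operators commute with unprimed ones. In particular, $H_i$ has the same commutators with $E_j$ and $F_j$ as $h_i$ has. So $E_i,F_i,H_i$ define a representation of the Lie algebra $\tilde\g$ given by the Chevalley relations without the Serre relations.

The $F_i$ kill $V_0$. By Lemma~\ref{points}(3), on $V_0$ we have
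\[
 H_i=y_i^ty_i/\hbar^2=1+c(h_i)/\hbar .
\]
The submodule generated by $V_0$ therefore surjects onto $V_0\otimes_\FF\Delta'$, where $\Delta'$ is the simple $\tilde\g$-module of lowest weight $\rho+c/\hbar$.

The Serre relations hold in $\Delta'$, because the Serre elements applied to any lowest weight vector generate a proper submodule. The value of $\rho+c/\hbar$ on every coroot is transcendental over $\C$, so the corresponding Verma module for $\g$ is simple. Hence $\Delta'=\Delta$.

By Proposition~\ref{characters} at $t=1$, the spaces $V$ and $V_0\otimes_\FF\Delta$ have the same finite dimension for each $\alpha$. So $V_0$ generates $V$, and the surjection is an isomorphism. Finally, on $V_\beta$ the operator $h^\infty$ equals $\langle\rho+\beta,h\rangle+c(h)/\hbar$, which is the stated formula.
\end{proof}

\section{The limit \texorpdfstring{$\hbar=0$}{h=0}}

Let $R=\Sym\g$, graded so that $\g$ has degree $2$. Put $R_+=\Sym\n_+$ and $R_{\geq0}=\Sym(\h\oplus\n_+)$. Let $\tau$ be the anti-involution of $\g$ which fixes $\h$ and exchanges $e_i$ with $-f_i$.

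\begin{prop}\label{takiff}
For every $\xi\in\g$, the operator $\hbar\xi^\infty$ preserves $M_\hbar$. The induced operators $\bar\xi$ on $M$ commute, so that $M$ is a graded $R$-module. They have the following properties.
\begin{enumerate}
\item $[\zeta,\bar\xi]=\overline{[\zeta,\xi]}$ for $\zeta=e_i,f_i,h_i$.
\item $\bar h=x(h)$ for $h\in\h$.
\item The adjoint of $\bar\xi$ is $\overline{\tau(\xi)}$.
\item An invariant $p\in R^\g$ acts as its image under the Chevalley isomorphism $R^\g\to R_0^W=S$.
\end{enumerate}
\end{prop}

\begin{proof}
The primed operators commute with $\xi^\infty$. Hence $[\zeta,\xi^\infty]=[\zeta,\xi]^\infty$ for $\zeta=e_i,f_i,h_i$. The set of $\xi$ for which $\hbar\xi^\infty$ preserves $M_\hbar$ is therefore an ideal of $\g$. It contains $e_i$, because $\hbar E_i=y_i$. So it is all of $\g$, and (1) holds.

The identity
\[
 [\hbar\xi_1^\infty,\hbar\xi_2^\infty]=\hbar\cdot\hbar[\xi_1,\xi_2]^\infty
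\]
shows that the reductions commute. Part (2) follows from Proposition~\ref{verma}, and (3) from $E_i^t=-F_i$.

For (4), let $p$ be homogeneous of polynomial degree $n$, and let $\tilde p\in U(\g)$ be its symmetrization. The operator $\hbar^n\tilde p^\infty$ preserves $M_\hbar$ and reduces to $p$. By Harish-Chandra's theorem, it acts on $V_0\otimes\Delta$ by the scalar $\hbar^n\gamma(c/\hbar)$, where $\gamma\in R_0^W$ has leading term $p|_\h$. This scalar lies in $S[\hbar]$ and is congruent to $p|_\h$ modulo $\hbar$.
\end{proof}

\begin{prop}\label{free}
The module $M$ is free over $S\otimes R_+$, and also over $R_{\geq0}$. Restriction induces an isomorphism $M/\bar\n_+M\cong P$, where $P=P_\hbar/\hbar P_\hbar$.
\end{prop}

\begin{proof}
Since $P_\hbar$ is free over $S[\hbar]$, we can lift it isomorphically to a graded $S[\hbar]$-submodule $\tilde P\subset M_\hbar$. Applying ordered monomials in the operators $\hbar\xi^\infty$, for root vectors $\xi\in\n_+$, gives a graded $S[\hbar]$-linear map
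\[
 m\colon R_+\otimes\tilde P\longrightarrow M_\hbar .
\]

By Proposition~\ref{verma}, $V$ is free over $U(\n_+)$, and $\n_+^\infty V=\bigoplus_{\beta\ne0}V_\beta$. The space $\tilde P\otimes\KK$ is a complement to this subspace. So $m$ is an isomorphism over $\KK$, and in particular it is injective. By Proposition~\ref{characters}, its source and target both have character $\chi(1-t)^{-r-1}\Pi_+\Pi_-$. Hence $m$ is bijective.

Reducing modulo $\hbar$ shows that $M$ is free over $S\otimes R_+$. Restriction kills $\bar\n_+M$, and so it induces the stated isomorphism.

This isomorphism is $R_0$-linear by Proposition~\ref{takiff}(2), and $P$ is free over $R_0$. Lifting a homogeneous basis of $P$ gives a surjection onto $M$ from a free $R_{\geq0}$-module of the same character. It is an isomorphism.
\end{proof}

Let $N\subset M$ be the common kernel of the $\bar\xi$ with $\xi\in\n_-$.

\begin{prop}\label{socle}
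As a graded $R_{\geq0}$-module, $N$ is a direct summand of $M$. It is isomorphic to $R_{\geq0}\otimes L$, where $L$ is a vector space in degree zero with character $\chi$.
\end{prop}

\begin{proof}
By Proposition~\ref{free}, the Koszul complex $M\otimes\bigwedge^\bullet\n_+$ is a resolution of $P$. In each weight, the augmented complex is a bounded exact complex of finite free $S$-modules. So its $S$-dual is exact. By Poincar\'e duality and Proposition~\ref{takiff}(3), this dual is the Koszul complex
\[
 0\to N\to M\to M\otimes\n_-^*\to\dots\to M\otimes{\textstyle\bigwedge^\nu}\n_-^*\to0 ,
\]
and $N$ is dual to $P$.

The differentials are $R_{\geq0}$-linear, because $R$ is commutative. All terms other than $N$ are free over $R_{\geq0}$. The complex therefore splits, starting from the right. So $N$ is a graded direct summand of a free module, and is itself free by Nakayama's lemma.

A basis of $P$ over $S$ has character $\chi\pi\Pi_-$. The dual basis has character $\chi\pi\Pi_+$. Hence
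\[
 \ch N=\chi(1-t)^{-r}\Pi_+=\chi\cdot\ch R_{\geq0},
\]
and this determines the character of a basis of $N$ over $R_{\geq0}$.
\end{proof}

\section{The main theorem}

We identify $\operatorname{Spec}R=\g^*$ with $\g$ by the Killing form. Let $z_1,\dots,z_\nu$ be a basis of root vectors in $\n_-$. They generate the ideal $J\subset R$ of the Borel subalgebra $\bb_-=\h\oplus\n_-$. The module of delta functions along $\bb_-$ is
\[
 \D=H^\nu_J(R)=R_{\geq0}\otimes(z_1\cdots z_\nu)^{-1}\C[z_1^{-1},\dots,z_\nu^{-1}] .
\]

The adjoint vector fields $\partial_\zeta$, for $\zeta\in\g$, act on $\D$ and satisfy $[\partial_\zeta,\bar\xi]=\overline{[\zeta,\xi]}$. The vector $(z_1\cdots z_\nu)^{-1}$ has weight $2\rho$, and we place it in degree zero. Then
\[
 \ch\D=e^{2\rho}(1-t)^{-r}\Pi_+\Pi_- .
\]
We grade $H^\nu_{\n_-}(\cN,\cO)$ in the same way.

\begin{thm}\label{main}
Let $G$ be simple and simply connected, and let $\eta$ be a dominant coweight. The operators $e_i,f_i,h_i$ define actions of $\g$ on $M$ and $A$. There are isomorphisms of graded $\g$-modules and $R$-modules
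\begin{align*}
 \bigoplus_\alpha H^*_G(Q^\alpha_\eta,K)&\cong L_\eta\otimes H^\nu_{\bb_-}(\g,\cO),\\
 \bigoplus_\alpha H^*(Q^\alpha_\eta,K)&\cong L_\eta\otimes H^\nu_{\n_-}(\cN,\cO).
\end{align*}
Here $L_\eta$ lies in degree zero, $\g$ acts diagonally, and $R$ acts on the second factor. The Chern class $x(h)$ acts as the linear function $h\in R$, and $H_G^*(\mathrm{pt})$ acts as the ring of invariant polynomials.
\end{thm}

\begin{proof}
We first identify the $R$-module. Shift the weights of the space $L$ of Proposition~\ref{socle} by $-2\rho$, so that $\ch L=\ch L_\eta$. Choose a graded $R_{\geq0}$-linear retraction $s\colon M\to N=L\otimes R_{\geq0}$. Define $\Theta\colon M\to L\otimes\D$ by
\[
 \Theta(v)=\sum_{a\in\mathbb N^\nu}s(z^av)\,z_1^{-a_1-1}\cdots z_\nu^{-a_\nu-1}.
\]
The sum is finite, because the weights of $M$ are bounded below. The map $\Theta$ is $R$-linear, preserves degree and weight, and is injective on $N$.

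The $z_a$ commute and act locally nilpotently, so every nonzero $R$-submodule of $M$ meets $N$. Hence $\Theta$ is injective. Both sides have character $\chi(1-t)^{-r}\Pi_+\Pi_-$, so $\Theta$ is an isomorphism.

Next we transport $e_i$ and $f_i$ along $\Theta$. By Proposition~\ref{takiff}(1), the differences $e_i-\partial_{e_i}$ and $f_i-\partial_{f_i}$ are $R$-linear endomorphisms of $L\otimes\D$ of degree zero.

The submodule of $\D$ killed by $J^n$ is $\Hom_{R_{\geq0}}(R/J^n,R_{\geq0})$. So $\operatorname{End}_R\D$ is the $J$-adic completion of $R$, whose homogeneous elements of degree zero are the constants. It follows that
\[
 e_i=e_i^L\otimes1+1\otimes\partial_{e_i},\qquad
 f_i=f_i^L\otimes1+1\otimes\partial_{f_i}
\]
for some endomorphisms $e_i^L$ and $f_i^L$ of $L$, of weights $i$ and $-i$.

Proposition~\ref{chevalley} now gives $[e_i^L,f_j^L]=\delta_{ij}h_i$ on $L$. Since $L$ is finite-dimensional, the Serre relations hold on it by the representation theory of $\mathfrak{sl}_2$. Thus $L$ is a $\g$-module with the character of $L_\eta$, and so $L\cong L_\eta$. This proves that $\g$ acts on $M$, and it proves the first isomorphism. The last sentence of the theorem is Proposition~\ref{takiff}(2) and (4).

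Finally,
\[
 A=M/S_{>0}M\cong L_\eta\otimes(\D/R^\g_{>0}\D).
\]
The ideal $J$ has $\nu$ generators, so $H^\nu_J$ is right exact. Hence $\D/R^\g_{>0}\D=H^\nu_J(R/R^\g_{>0}R)$. By Kostant's theorem, $R/R^\g_{>0}R=\C[\cN]$. Since $\cN\cap\bb_-=\n_-$ as sets, we obtain the second isomorphism.
\end{proof}

\part{Connections}

It remains to deduce the tilting property, and to compare our operators with those for which the conjectures were stated.

\section{Relation to tilting modules}

Verma modules are taken with lowest weights. A module is \emph{tilting} if it has a filtration by Verma modules and a filtration by dual Verma modules. The module $A$ has infinite length, but each of its summands with a fixed generalized central character has finite length.

That $H^\nu_{\n_-}(\cN,\cO)$ is tilting is explained in \cite[\S6]{FK}. We give a direct argument for completeness.

\begin{lem}\label{vanishing}
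$H^k(\n_-,\D)=0$ for $k>0$.
\end{lem}

\begin{proof}
Let $X$ be the flag variety of $\g$, and let $Z=\{(\bb,y):y\in\bb\}\subset X\times\g$. Let $\delta$ be the $D$-module of delta functions along $Z$. Each weight space of $H^k(\n_-,\D)$ is the space of $\g$-invariants in $H^k(X\times\g,\cO(\lambda)\otimes\delta)$, for some integral weight $\lambda$. We show that these groups vanish for $k>0$. By translation onto walls, we may assume that $\lambda=w\cdot\lambda_0$ with $\lambda_0$ dominant.

We use two results of Beilinson--Bernstein \cite{BB1,BB2}. The functor $\Gamma(\cO(\lambda_0)\otimes-)$ is exact on $D$-modules, and
\[
 R\Gamma(\cO(w\cdot\lambda_0)\otimes\delta)\cong R\Gamma(\cO(\lambda_0)\otimes I\delta).
\]
Here $I$ is convolution with the $!$-extension of the constant perverse sheaf on an orbit $O\subset X\times X$ of dimension $\nu+\ell(w)$. So $I\delta$ corresponds to $g_!\C[\dim Z']$, where
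\[
 Z'=\{(\bb,\bb',y):(\bb,\bb')\in O,\ y\in\bb\},\qquad g(\bb,\bb',y)=(\bb',y).
\]

A point of $Z'\times_{X\times\g}Z'$ is a point $(\bb_1,\bb')$ of $O$, a second Borel subalgebra $\bb_2$, and an element of $\bb_1\cap\bb_2$. If $\bb_1$ and $\bb_2$ are in relative position $v$, the last two choices have dimensions at most $\ell(v)$ and $\dim\bb-\ell(v)$. The fiber product therefore has dimension at most $\dim Z'$. So $g$ is semismall, and $g_!\C[\dim Z']$ lies in nonpositive perverse degrees. The vanishing follows.
\end{proof}

\begin{cor}\label{tilting}
For every $G$ and $\eta$, the $\g$-module $A$ is tilting. In particular, it is free over $U(\n_+)$.
\end{cor}

\begin{proof}
By Theorem~\ref{main}, $M$ has a finite $\n_-$-stable filtration with quotients $\D$. Since $M$ is free over $S$, the module $A$ has a finite Koszul resolution by sums of copies of $M$. Lemma~\ref{vanishing} thus gives $H^1(\n_-,A)=0$.

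This says that $\operatorname{Ext}^1$ from any Verma module to $A$ vanishes in category $\cO$. So $A$ has a dual Verma filtration \cite[Theorem 6.13]{Hu}. The Poincar\'e pairing identifies $A$ with its contragredient dual, so $A$ also has a Verma filtration.
\end{proof}

\section{Relation to the operators of Feigin--Finkelberg--Kuznetsov--Mirkovi\'c}

In \cite[\S4]{FFKM}, the generator $e_i$ comes from a nonzero morphism
\[
 \IC(\partial_iQ^{\alpha+i})\to\IC(Q^{\alpha+i})[1],
\]
where $\partial_iQ^{\alpha+i}$ is the image of $Q^\alpha\times C$. The generator $f_i$ comes from the Verdier dual morphism. By adjunction, these morphisms are nonzero classes of degree zero supported on $Y_i$ and on its transpose.

The action in \cite[\S7]{FFKM} is obtained from the same local classes. Its underlying space is the cohomology of the convolutions $\kappa_*\IC(Q^\alpha_\eta)$, which is our $A$ up to a shift of degree. The next proposition shows that the normalization of the classes is immaterial.

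\begin{prop}
Consider an action of $\g$ on $A$ with the same weight spaces as ours. Suppose that, for each $\alpha$, its Chevalley generators are induced by nonzero classes of degree zero supported on $Y_i$ and on its transpose. Then it is isomorphic to our action.
\end{prop}

\begin{proof}
Write $A^\alpha=H^*(Q^\alpha,K)$. By Lemma~\ref{estimate}, the new generators are $a_i(\alpha)e_i$ on $A^\alpha$ and $b_i(\alpha)f_i$ on $A^{\alpha+i}$, for nonzero scalars $a_i(\alpha)$ and $b_i(\alpha)$. By Corollary~\ref{tilting} and duality, the $e_i$ are injective and the $f_i$ are surjective.

Fix $i$, and put $u=a_ib_i$. Comparing the two commutation relations on $A^\alpha$ gives
\[
 \bigl(u(\alpha-i)-u(\alpha)\bigr)e_if_i=\bigl(1-u(\alpha)\bigr)\langle\alpha+2\rho,h_i\rangle .
\]
If $A^{\alpha-i}\neq0$, the operator $e_if_i$ is nonzero. It is not invertible, because $\dim A^{\alpha-i}<\dim A^\alpha$ by Proposition~\ref{characters}. So $u$ is constant along each string in the direction $i$. Choosing $\alpha$ in the string with $\langle\alpha+2\rho,h_i\rangle\ne0$ shows that $u=1$.

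For $i\ne j$, the operator $e_if_j=f_je_i$ is nonzero on $A^{\alpha+j}$ whenever $A^\alpha\neq0$. The corresponding relation for the new generators then gives
\[
 a_i(\alpha)\,a_j(\alpha+i)=a_j(\alpha)\,a_i(\alpha+j).
\]
Hence $a_i(\alpha)=\sigma(\alpha+i)/\sigma(\alpha)$ for some nowhere vanishing function $\sigma$ on $w_0\eta+\Lambda_+$. Multiplication by $\sigma(\alpha)$ on $A^\alpha$ is the required isomorphism.
\end{proof}

Theorem~\ref{main} with $\eta=0$ is therefore the conjecture \eqref{conj} of \cite{FK,FFKM}. For general $\eta$ it is the conjecture of \cite[\S7.6]{FFKM}.

\section{Relation to semi-infinite cohomology}

The motivation for \eqref{conj} in \cite{FK} was Feigin's prediction that the semi-infinite cohomology of the small quantum group is the local cohomology of the nilpotent cone. That prediction was proved by Arkhipov \cite{Ar}. On the quantum side, $\C[\cN]$ acts because it is the ordinary cohomology ring of the small quantum group.

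Theorem~\ref{main} supplies the corresponding structure on the geometric side. The coordinates on $\h$ act by Chern classes of the tautological line bundles. The simple root coordinates act by adding and removing a defect at one point of the curve. The equations of the nilpotent cone are the characteristic classes of $G$, which vanish when equivariance is forgotten.

\end{document}
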